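\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,times}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{sett}[thm]{Setting}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\def\Q{{\mathbb Q}}\def\Z{{\mathbb Z}}\def\R{{\mathbb R}}\def\C{{\mathbb C}}
\def\F{{\mathbb F}}\def\E{{\mathbb E}}
\def\bP{{\mathbf P}}\def\bQ{{\mathbf Q}}
\def\cA{{\mathscr A}}\def\cP{{\mathscr P}}\def\cZ{{\mathscr Z}}
\def\cO{{\mathscr O}}\def\cX{{\mathscr X}}\def\cW{{\mathscr W}}
\def\fp{{\mathfrak p}}\def\fc{{\mathfrak c}}\def\fD{{\mathfrak D}}\def\fU{{\mathfrak U}}
\def\reg{{\mathrm{reg}}}\def\an{{\mathrm{an}}}\def\dR{{\mathrm{dR}}}
\def\Sel{{\mathrm{Sel}}}\def\Res{{\mathrm{Res}}}\def\Hom{{\mathrm{Hom}}}
\def\End{{\mathrm{End}}}\def\Gal{{\mathrm{Gal}}}\def\ord{{\mathrm{ord}}}
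\def\ot{\otimes}\def\lra{\longrightarrow}\def\ve{\varepsilon}
\def\ol#1{\overline{#1}}

\begin{document}
\title[Non-vanishing of syntomic regulators]{Non-vanishing of syntomic regulators on $K_2$ of curves over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a curve of genus $g$ over $\Q$ whose Jacobian has no factor with everywhere potentially good reduction. We show that, for every prime $p$ and every finite extension $K$ of $\Q_p$, the syntomic regulator on $K_2(X_K)$ has rank at least $g[K:\Q_p]$, which is half of the dimension of $H^1_\dR(X_K/K)$. For a generic curve of genus at least two, Asakura and Saito proved that this regulator is zero.
\end{abstract}
\maketitle

\section{Introduction}
This paper gives a lower bound for the image of the syntomic regulator on $K_2$ of curves of arbitrary genus which are defined over number fields.

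\medskip

Let $K$ be a finite extension of $\Q_p$ and $X$ a curve of genus $g$ over $K$. We consider the $p$-adic regulator
\begin{equation}\label{reg}
\reg:K_2(X)\ot\Q_p\lra H^1(K,H^1(X_{\ol K},\Q_p(2))),
\end{equation}
and write $r(X/K)$ for its rank. The map factors through the syntomic regulator \cite{NN}. If $X$ has good reduction, then the target is $H^1_\dR(X/K)$ and the two regulators agree \cite{Be}. In general the target has dimension $2g[K:\Q_p]+t(X/K)$, where $t(X/K)$ is the first Betti number of the dual graph of a regular model with normal crossings.

Little is known about $r(X/K)$. Asakura and Miyatani \cite{AM} stress that it is already hard to show $r(X/K)>0$, and they develop a deformation method which computes the regulator of a symbol that moves in a family. There are formulas in terms of $p$-adic $L$-values for CM elliptic curves and modular curves \cite{CdS}, \cite{Br}, and a surjectivity theorem for Tate curves over subfields of cyclotomic extensions of $\Q_p$ \cite{A1}. All of these start from explicit elements of $K_2$, which in higher genus are available only on special curves (e.g.\ \cite{DJZ}).

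This restriction has a reason. Asakura and Saito \cite[Appendix]{AS} proved that \eqref{reg} is \emph{zero} when $g\geq2$ and $X$ is generic, that is, when $\mathrm{Spec}\,K$ dominates the moduli space over $\Q$. They asked whether $p$-adic regulators are surjective for varieties defined over number fields, and the question appears as Conjecture 1.0.1 in \cite{A2}. By their theorem, an answer for general curves must use the arithmetic of the field of definition.

For a curve $X$ over a number field, let $J^\flat$ be the largest abelian subvariety of its Jacobian $J$ which has potentially good reduction at every finite place. Put $g_*=g-\dim J^\flat$. Thus $g_*>0$ as soon as the stable reduction of $X$ at one place has a loop, and then $g_*=g$ if $J$ is simple.

\begin{thm}\label{main}
Let $X$ be a curve over a number field $F$, and $p$ any prime. Then
\[
\sum_{v|p}\bigl(r(X/F_v)-t(X/F_v)\bigr)\geq g_*[F:\Q].
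\]
If $F=\Q$, then for every finite extension $K$ of $\Q_p$ we have
\[
r(X/K)\geq g_*[K:\Q_p]+t(X/K).
\]
\end{thm}

There is no condition on $p$ or on the reduction at $p$. For $X$ over $\Q$, a loop at a single prime makes the syntomic regulator non-zero at all primes. For instance $g_*=g$ for the curves $y^2=x^n-x-1$ with $n\geq5$: their Jacobians are absolutely simple (\cite{Os}, \cite{Za}), and they have one node modulo any prime dividing the discriminant.

The group $SK_1(X)$ is the class group in the class field theory of curves over local fields \cite{Sa}. Its torsion is governed by \eqref{reg}.

\begin{cor}\label{SK1}
Let $X$ be a curve over $\Q$ with $g_*=g$. For every finite extension $K$ of $\Q_p$, the $p$-primary torsion of $SK_1(X_K)$ has corank at most $g[K:\Q_p]$.
\end{cor}

For a generic curve of genus $g\geq 2$ the corank is $2g[K:\Q_p]+t(X/K)$ by \cite{AS}.

We do not prove the full conjecture. Theorem \ref{main} gives half of the predicted value of $r-t$ when $g_*=g$, it gives no non-vanishing when $g_*=0$, and for $F\neq\Q$ it only controls the sum over $v|p$. Our argument does show that the full statement for $K_2$ of curves follows from the Bloch--Kato conjecture over $\Q$ (Remark \ref{BK}).

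\medskip

The proof has two parts. We first construct elements of $K_2$ of a curve over $\Q$ with prescribed boundary at the bad primes (\S\ref{symbol-sect}, \S\ref{boundary-sect}). Their existence is predicted by Beilinson's conjectures; for elliptic curves see \cite{BG}, \cite{SS}. The elements are not explicit. We take a large family of symbols $\{f,g\}$ whose divisors meet on the arithmetic surface only above small primes, and show by a second moment argument that a suitable combination has trivial tame symbols. The required counting is done in the Appendix. In the second part we find a twist of the Jacobian which changes nothing at $p$ and makes a dual Selmer group vanish (\S\ref{twist-sect}). If the local image at $p$ were too small, then Poitou--Tate duality for this twist would leave no room for the elements just constructed (\S\ref{reg-sect}).

\medskip

We close with the origin of the techniques. Relations among smooth elements are the basis of index calculus. The treatment of additive functions follows the spirit of the Tur\'an--Kubilius inequality \cite{El} and of rank bounds for design matrices \cite{BDWY}. Lemma \ref{hecke} is a large sieve argument of the kind used in \cite{DK}, and the real case of Lemma \ref{move} goes back to \cite{Sc}. Lowering Selmer ranks by twists ramified at well chosen primes is a method of Mazur and Rubin \cite{MR}; the cochain computation in \S\ref{twist-sect} is modeled on the Cassels--Tate pairing.

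\subsection*{Notation.}
A curve is smooth, projective and geometrically connected. For a curve $C$ we denote by $K_2^T(C)$ the kernel of the tame symbol on $K_2$ of the function field, tensored with $\Q$. It is the weight two part of $K_2(C)\ot\Q$, and the regulator factors through it. For an abelian variety $A$ we put $V(A)=V_pA(1)$, so that $V(J)=H^1(X_{\ol K},\Q_p(2))$. We write $e(x)=\exp(\sqrt{-1}\,x)$, and $\E$ for expectation.

\section{Milnor symbols with trivial tame symbols}\label{symbol-sect}
\subsection{Admissible pairs}
We work with symbols whose tame symbols have absolute value one at all infinite places. This removes units from the problem.

\begin{sett}\label{setting}
Let $Z$ be a curve over $\Q$ with a faithful action of $G=\{1,\sigma_1,\sigma_2,\iota\}\cong(\Z/2)^2$, such that $\sigma_1$ has a fixed point over $\ol\Q$. Put $Z_i=Z/\sigma_i$ and $Y=Z/G$. Let $L$ be an ample line bundle on $Y$, let $n_2\gg n_1\gg0$, and put $V_i=H^0(Z_i,L^{n_i})$. For non-zero $h\in V_1$ and $B\in V_2$, let $A_h$ and $A_B$ be their divisors on $Z$, and put
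\[
f_h=h/\sigma_2h,\qquad g_B=B/\sigma_1B.
\]
\end{sett}

\begin{defn}
A pair $(h,B)$ over $\Q_v$ is \emph{admissible} if $A_h$ and $A_B$ have disjoint images in $Y$ and the following holds.
\begin{itemize}
\item For $v$ finite: $|g_B|=1$ on $A_h$, and $|f_h|=1$ on $A_B$.
\item For $v=\infty$: both divisors are reduced, and complex conjugation acts as $\sigma_1$ on the points of $A_h$ and as $\sigma_2$ on the points of $A_B$.
\end{itemize}
These are open conditions.
\end{defn}

\begin{thm}\label{exist}
Suppose that there is an admissible pair $(h_\infty,B_\infty)$ over $\R$. For each $q$ in a finite set $\Sigma$ of primes, let $\cO_q$ be a neighborhood of an admissible pair $(h_q,B_q)$ over $\Q_q$. Then there are pairs $(h_j,B_j)\in V_1\times V_2$ lying in all $\cO_q$, and $c_j\in\Q$, such that
\[
\sum_jc_j=1,\qquad \sum_jc_j\{f_{h_j},g_{B_j}\}\in K_2^T(Z).
\]
\end{thm}

\subsection{Random sections}\label{random}
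Two sections on $Y$ without common zero form an admissible pair at every prime, so we may enlarge $\Sigma$ at will. We assume that $2\in\Sigma$ and that $Z$, the action of $G$ and $L$ have good reduction outside $\Sigma$. Let $\cZ$ be the model over $\Z[1/\Sigma]$, and $\cA_h,\cA_B\subset\cZ$ the zero schemes of integral sections.

Let $S\to\infty$ and $y=S^{1/20}$. A \emph{random} $h$ is drawn from the sections which are integral outside $\Sigma$ and congruent to $h_q$ modulo a fixed high power of $q$ for $q\in\Sigma$. Its probability is proportional to $\Phi_1(h/S)$, where $\Phi_1\geq0$ is a smooth bump function supported near $h_\infty$. A random $B$ is defined likewise with a weight $\Phi_2(B/T)$, $T\geq S$. We make the neighborhoods so small that every such pair lies in all $\cO_q$ and is admissible at $\Sigma\cup\{\infty\}$. By Poisson summation, $h$ and $B$ are equidistributed in their lattice cosets modulo every integer $\leq S^{1/2}$, with an error smaller than any power of $S$.

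Let $\cP$ be the set of points $\fp\in\cZ(\F_\ell)$ with trivial stabilizer in $G$, where $\ell=\ell(\fp)$ runs over the primes in $(y,2y]$. By Weil's bound,
\[
m:=\sum_{\fp\in\cP}\ell(\fp)^{-2}\asymp1/\log y .
\]
We define a law $\bQ$ on tuples $(h,B,\fp_1,\fp_2)$. First choose $\fp_1,\fp_2\in\cP$ over distinct primes $\ell_1,\ell_2$, with probability proportional to $(\ell_1\ell_2)^{-2}$. Then choose $h$ and $B$ independently, each conditioned to vanish at $\fp_1$ and $\fp_2$. The law of $(h,\fp_1,\fp_2)$ is invariant when $\sigma_1$ is applied to either point, and that of $(B,\fp_1,\fp_2)$ is invariant when $\sigma_2$ is.

\begin{lem}\label{model}
The following hold for $h$, and likewise for $B$.
\begin{enumerate}
\item Under $\bQ$, up to $o(1)$ in total variation, $h$ has its original law, and given $h$ the points $\fp_1,\fp_2$ are independent with the law $\pi_h$ proportional to $1/\ell(\fp)$ on $\cP_h:=\cP\cap\cA_h$.
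\item Let $|F(h,\fp)|\leq1$ and $\ol F(\fp)=\E[F(h,\fp)\mid h(\fp)=0]$. Then $\E[F(h,\fp_1)\mid\fp_1,\fp_2]=\ol F(\fp_1)+o(1)$ in $L^2(\bQ)$. If $F$ depends only on $h$, then $\ol F(\fp_1)=\E F+o(1)$ in $L^2(\bQ)$. Both estimates are uniform in $F$.
\end{enumerate}
\end{lem}
\begin{proof}
Up to negligible errors, the events $h(\fp)=0$ for $\fp\in\cP/\sigma_1$ have probability $1/\ell(\fp)$ and are pairwise independent. Hence $m^{-1}\sum_{\fp\in\cP_h}1/\ell(\fp)\to1$ in $L^2$, which gives (1). For $F=F(h)$, Bessel's inequality gives $\sum_\fp\ell(\fp)^{-1}|\ol F(\fp)-\E F|^2\ll1$. So the mean square of $\ol F-\E F$ is $O(\log y/y)$. The same argument applies after conditioning on $h(\fp_1)=0$, which proves (2).
\end{proof}

A \emph{configuration} is a tuple $(h,B,\fp_1,\dots,\fp_u)$, with $\fp_j\in\cP$ over distinct primes, such that $\cA_h\cap\cA_B$ is the reduced scheme $\{\fp_1,\dots,\fp_u\}$. The next proposition is proved in the Appendix.

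\begin{prop}\label{count}
There are constants $u$ and $C$ with the following property. Let $\eta>0$. For suitable $\Sigma$, $\Phi_i$, $T=T(S)$ and all large $S$, there are a positive measure $\bP$ on configurations, symmetric in the $\fp_j$, and a function $\omega(\ell_1,\ell_2)$ with $C^{-1}\leq\omega\leq C$, such that
\[
\Bigl|\int F_1F_2\,d\bP-\E_\bQ[\omega F_1F_2]\Bigr|\leq\eta
\]
for all functions $F_1(h,\fp_1,\fp_2)$ and $F_2(B,\fp_1,\fp_2)$ bounded by $1$.
\end{prop}

\subsection{Proof of Theorem \ref{exist}}
Suppose that the conclusion fails. Then there is a linear form on $\bigoplus_{z\in Z}\Q(z)^\times\ot\Q$ which takes the value $1$ on the tame symbol of $\{f_h,g_B\}$, for every pair lying in all $\cO_q$.

For our pairs, the contribution of the zeros and poles of $f_h$ is an additive function of $g_B|_{A_h}$, and this function depends only on $h$. The element $g_B|_{A_h}$ has absolute value one at all infinite places. By Kronecker's theorem it is determined, up to roots of unity, by its divisor. For a configuration, $\cA_h$ is regular at the $\fp_j$ and this divisor is $\sum_j(\fp_j-\sigma_1\fp_j)$; there is no component above $\Sigma$, by admissibility. The same applies to $f_h|_{A_B}$. So there are real numbers $\varphi_h(\fp)$ and $\psi_B(\fp)$, taken to be zero at non-regular points, with
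\[
\varphi_h(\sigma_1\fp)=-\varphi_h(\fp),\qquad\psi_B(\sigma_2\fp)=-\psi_B(\fp),
\]
such that every configuration satisfies
\begin{equation}\label{eq1}
\sum_{j=1}^u\bigl(\varphi_h(\fp_j)-\psi_B(\fp_j)\bigr)=1.
\end{equation}
We show that this is impossible for small $\eta$ and large $S$. We have no bound for $\varphi$ and $\psi$, so we exponentiate. Implied constants depend only on $u$ and $C$, and terms $o(1)$ are absorbed in $\eta$.

\medskip\noindent\emph{Step 1: centering.}
Let $\mu_\fp$ be the law of $\varphi_h(\fp)$ for random $h$ through $\fp$, and $\nu_\fp$ that of $\psi_B(\fp)$. Let $c$ be a random function on $\cP$, odd under $\sigma_1$ and $\sigma_2$ and independent on distinct $G$-orbits, such that $c(\fp)$ has the law $(\mu_\fp+\mu_{\iota\fp})/2$. From now on all averages include an average over $c$. For $t\geq0$ put
\begin{gather*}
\alpha_j=\varphi_h(\fp_j)-c(\fp_j),\qquad\beta_j=\psi_B(\fp_j)-c(\fp_j),\\
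a_j=|e(t\alpha_j)-1|,\qquad b_j=|e(t\beta_j)-1|,\qquad z_j=e(t\alpha_j-t\beta_j).
\end{gather*}
Let $\delta_t(h)$ be the mean of $a_1^2$ under $\pi_h$, let $\delta_t(B)$ be the mean of $b_1^2$ under $\pi_B$, and put $D(t)=\E\delta_t(h)+\E\delta_t(B)$.

For two laws let $\|\mu,\nu\|^2$ be the mean of $|e(ta-tb)-1|^2$ for independent samples $a,b$. This satisfies the triangle inequality, and oddness gives $\|\mu_{\iota\fp},\nu_\fp\|=\|\mu_{\sigma_2\fp},\nu_{\sigma_2\fp}\|$. So, up to $o(1)$, $\E\delta_t(B)$ is the mean of $\|\mu_\fp,\nu_\fp\|^2$, and $\E\delta_t(h)$ is at most four times as large. Lemma \ref{model} and Proposition \ref{count} give
\begin{equation}\label{eq2}
D(t)\ll\int|z_1-1|^2d\bP+\eta.
\end{equation}

\noindent\emph{Step 2: the second moment.}
Complex numbers of absolute value one satisfy
\begin{equation}\label{eq3}
\Bigl|\prod_jz_j-1-\sum_j(z_j-1)\Bigr|\leq\sum_{j<k}|z_j-1||z_k-1|.
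\end{equation}
Here $\prod z_j=e(t)$ by \eqref{eq1}, and $|z_j-1|\leq a_j+b_j$. By Lemma \ref{model}, the integrals of $a_1^2a_2^2$, $a_1^2b_2^2$ and $b_1^2b_2^2$ are all $\ll D_2(t)+\eta$, where $D_2(t)=\E\delta_t(h)^2+\E\delta_t(B)^2$. The real parts of the $z_j-1$ have the same sign. Therefore
\[
u\int|z_1-1|^2d\bP+u(u-1)\int\mathrm{Im}\,z_1\,\mathrm{Im}\,z_2\,d\bP\ll t^2+D_2(t)+\eta.
\]
Write
\begin{equation}\label{eq4}
\mathrm{Im}\,z_j=\sin t\alpha_j-\sin t\beta_j+R_j,\qquad R_j=\mathrm{Im}\bigl((e(t\alpha_j)-1)(e(-t\beta_j)-1)\bigr).
\end{equation}
Consider a term $\sin t\alpha_1\cdot F(h,\fp_2)F'(B,\fp_2)$ with bounded $F,F'$. We pass from $\bP$ to $\omega\bQ$, and replace $F'$ by $\ol{F'}(\fp_2)$ using Lemma \ref{model} (2). The result is odd under $\fp_1\mapsto\sigma_1\fp_1$. So the integral of the term is $O(\eta)$. The same holds with $\sin t\beta_1$ in place of $\sin t\alpha_1$, and with the indices exchanged. This covers all terms of $\mathrm{Im}\,z_1\,\mathrm{Im}\,z_2$ except $R_1R_2$, and $|R_1R_2|\leq a_1^2a_2^2+b_1^2b_2^2$. With \eqref{eq2} we get
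\begin{equation}\label{eq5}
D(t)\ll t^2+D_2(t)+\eta.
\end{equation}

\noindent\emph{Step 3: few sections have large $\delta_t$.}
Fix a small $\ve>0$. Suppose that $0<t_0\leq\ve$ and $D\leq\ve^2$ on $[0,t_0]$. Let $H$ be the set of $h$ such that $\delta_{t_h}(h)=\ve$ for some $t_h\leq t_0$, and let $\kappa$ be its probability. Put $b_j^*=\sup_{t\leq t_0}b_j$. Since $(b_j^*)^2\ll t_0^{-1}\int_0^{t_0}b_j^2\,dt$, the mean of $(b_j^*)^2$ is $O(\ve^2)$. For $h\in H$ and $t=t_h$, \eqref{eq1} and \eqref{eq3} give
\[
\Bigl|\sum_j(e(t_h\alpha_j)-1)\Bigr|\leq\ve+\sum_jb_j^*+\sum_{j<k}a_ja_k.
\]
Square this and integrate over the configurations with $h\in H$. By Lemma \ref{model} the right side gives $O(\kappa\ve^2+\eta)$. On the left, the products of two distinct sines give $O(\eta)$ by oddness, and the diagonal terms give $\gg\kappa\ve-O(\eta)$. Thus $\kappa\ll\eta/\ve$ if $\ve$ is small. The same argument applies to $B$.

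Outside $H$ we have $\delta_t(h)<\ve$ on $[0,t_0]$ by continuity. Hence $D_2(t)\leq\ve D(t)+O(\eta/\ve)$, and \eqref{eq5} yields
\begin{equation}\label{eq6}
D(t)\ll t^2+\eta/\ve\qquad(t\leq t_0).
\end{equation}
Choose $t_1>0$ small in terms of $\ve$, and then $\eta$ small. For $t_0\leq t_1$ the bound \eqref{eq6} improves the hypothesis to $D\leq\ve^2/2$. As $D$ is continuous and $D(0)=0$, \eqref{eq6} holds on all of $[0,t_1]$.

\medskip\noindent\emph{Step 4: the first moment.}
Take imaginary parts in \eqref{eq3} and integrate. The two sines in \eqref{eq4} have integral $O(\eta)$ by oddness. The terms $R_j$ and $|z_j-1||z_k-1|$ have integral $O(D(t)+\eta)$. Therefore $\sin t_1\ll t_1^2+\eta/\ve$. This is false for small $t_1$ and smaller $\eta$. \qed

\section{The boundary map}\label{boundary-sect}
\subsection{Double residues}
Let $w$ be a prime and $C$ a curve over $\Q_w$. We recall some facts on the Berkovich space $C^\an$ (see \cite{Th}). A point $\zeta$ of type 2 is a discrete valuation of the function field. Its residue field is the function field of a curve over a finite field, whose closed points $P$ are the directions at $\zeta$. For $\xi\in K_2(\Q_w(C))$ put
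\[
\partial_P(\xi)=\deg(P)\,\ord_P(\partial_\zeta\xi),
\]
where $\partial_\zeta$ is the tame symbol and the degree is taken over $\F_w$. For a finite morphism $\pi$, the map $\partial_P\circ\pi_*$ is the sum of the $\partial_{P'}$ over the directions $P'$ above $P$.

The dual graph $\Gamma$ of a regular model with strict normal crossings is a retract of $C^\an$. A node $P$ on components of multiplicities $m,m'$ gives an edge of length $1/(mm'\deg P)$. For a rational function $f$, the function $v(f)=-\log_w|f|$ is piecewise linear on $\Gamma$. The sum of its outgoing slopes at $a\in\Gamma$ is minus the degree of the part of $\mathrm{div}f$ which retracts to $a$. It is constant on each component of $C^\an\setminus\Gamma$ not meeting $\mathrm{div}f$. With derivatives in the direction $P$ and a suitable sign convention, we have the Wronskian formula
\begin{equation}\label{wronskian}
\partial_P\{f,g\}=v(f)v(g)'-v(g)v(f)'.
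\end{equation}
Orient the edges of $\Gamma$. Let $\partial_w(\xi)$ be the $1$-chain whose coefficient on an edge is $\partial_P(\xi)$, for the initial direction $P$ of that edge. On $K_2^T(C)$ this is the boundary map of the localization sequence, with values in $H_1(\Gamma,\Q)$.

\begin{thm}\label{boundary}
Let $C$ be a curve over $\Q$ with a rational point, and $\Gamma_w$ its dual graph at $w$. Then $(\partial_w)_w:K_2^T(C)\to\bigoplus_wH_1(\Gamma_w,\Q)$ is surjective.
\end{thm}

For the proof we prepare three lemmas. Fix a prime $w$ and a simple closed path $\fc\subset\Gamma_w$.

\subsection{An auxiliary curve}
\begin{lem}\label{auxiliary}
There are a curve $Z$ as in Setting \ref{setting} and an $\iota$-invariant finite morphism $\pi:Z\to C$ with the following properties.
\begin{enumerate}
\item For $i=1,2$ there are infinitely many $z\in Z(\C)$ with $\bar z=\sigma_iz$.
\item The dual graph $\Gamma_Z$ of an equivariant model at $w$ has a connected open subset $\fD$ whose four translates are disjoint and whose boundary points are fixed by $\iota$.
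\item $\fD$ contains exactly one simple closed path $\tilde\fc$. The map $\pi$ sends a neighborhood of $\tilde\fc$ isomorphically onto a neighborhood of $\fc$, and $\pi(\sigma_1\tilde\fc)$ does not meet $\Gamma_w$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $s$ be a section of a very ample line bundle on $C$ with a simple zero at a rational point $o$. Let $Y'\subset C\times C$ be the divisor of a general symmetric section $\tau$ of the exterior square of this bundle. It is a curve by Bertini's theorem. The involution $\sigma$ which exchanges the factors has fixed points on it. Put $Y=Y'/\sigma$ and $\Q(Y')=\Q(Y)(\sqrt\theta)$. We impose two local conditions on $\tau$ by weak approximation.

At $\infty$ we ask that $\tau(x,\bar x)$ change sign on $C(\C)$; this holds near $s_1\boxtimes s_1-s_2\boxtimes s_2$ for independent sections $s_1,s_2$. Then $Y(\R)$ contains an arc on which $\theta<0$.

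At $w$ we take $\tau$ close to $s\boxtimes s$. Let $\fU$ be an affinoid neighborhood of $\fc$ on which $s$ has no zero. By Hensel's lemma, for $x\in\fU$ the equation $\tau(x,x')=0$ has a unique solution $x'$ in a small disc around $o$, disjoint from $\fU$ and $\Gamma_w$. So the first projection has a section over $\fU$, whose image is disjoint from its $\sigma$-translate. This embeds $\fU$ in $(Y')^\an$ and in $Y^\an$.

Choose a connected open neighborhood $\fU^\circ$ of $\fc$, with closure in $\fU$, which contains no other simple closed path and whose boundary is a finite set of points of type 2. By Runge's theorem \cite[3.5]{Ra} and weak approximation there is $\theta_1\in\Q(Y)^\times$ with the following properties. It satisfies $|\theta_1-1|<|4|$ on $\fc$; it is a non-square in the completed residue field at each boundary point of $\fU^\circ$; it changes sign on the real arc; and it is a unit at the branch points of $Y'\to Y$. Then $\theta$ and $\theta_1$ are independent modulo squares over $\ol\Q$.

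Let $Z$ have function field $\Q(Y)(\sqrt\theta,\sqrt{\theta_1})$, where $\sigma_1$, $\sigma_2$, $\iota$ fix $\sqrt{\theta_1}$, $\sqrt{\theta\theta_1}$, $\sqrt\theta$ respectively. Let $\pi$ be the composition of $Z\to Y'$ with the first projection. Then $\sigma_1$ has fixed points, and (1) holds above the two parts of the arc. The cover $Z\to Y'$ splits near $\fc$; let $\tilde\fc$ be a lift. Let $\fD$ be the component containing $\tilde\fc$ of the complement in $\Gamma_Z$ of the fixed locus of $\iota$. The points above the boundary of $\fU^\circ$ are fixed by $\iota$, so $\fD$ lies above $\fU^\circ\subset(Y')^\an$. The double cover is trivial over the image of $\fD$, because it is trivial over $\fc$. This gives (2) and (3).
\end{proof}

\subsection{Local symbols}
\begin{lem}\label{move}
Let $M$ be an ample line bundle on a curve of genus $\gamma$ over $\Q_v$, and let $D_0\geq D_1$ be effective divisors with $\deg D_1>2\gamma$. Then there are $m,n>0$ and an effective divisor $D_1'$, as close to $D_1$ as we like, such that $mD_0-D_1+D_1'$ is the divisor of a section of $M^n$.
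\end{lem}
\begin{proof}
The Abel--Jacobi map is smooth at $D_1$. So the classes of $D_1'-D_1$ fill a neighborhood of zero in the compact group of $\Q_v$-points of the Jacobian. Some positive multiple of $\deg(D_0)M-\deg(M)D_0$ lies in this neighborhood.
\end{proof}

\begin{lem}\label{local}
Let $Z$ be as in Lemma \ref{auxiliary}. For all sufficiently divisible $n_1,n_2$ there are an admissible pair over $\R$, and an admissible pair $(h,B)$ over $\Q_w$ such that $\partial_w(\pi_*\{f_h,g_B\})$ is a non-zero multiple of $\fc$.
\end{lem}
\begin{proof}
Over $\R$, apply Lemma \ref{move} on $Z_i$, where $D_0=D_1$ is a sum of distinct real points coming from Lemma \ref{auxiliary} (1). In any multiple of the resulting divisor, we can move the copies of $D_1$ and $D_1'$ slightly in their linear systems to make them disjoint. This gives the real pair.

Over $\Q_w$ we first construct two piecewise linear functions $\phi_1,\phi_2$ on $\fD$ which vanish on its boundary. Choose an open interval $I$ inside an edge of $\tilde\fc$, with rational end points $a_1,a_2$. On the tree $\fD\setminus I$, let $\phi_1,\phi_2$ be the harmonic functions for which $(\phi_1,\phi_2)$ is $(1,0)$ at $a_1$ and $(0,1)$ at $a_2$. Their Wronskian $\phi_1\phi_2'-\phi_2\phi_1'$ is a flow which vanishes at the boundary of $\fD$. So it is a constant $W$ on the path from $a_1$ to $a_2$ and zero elsewhere. Here $W$ is rational, and $W>0$ by the maximum principle.

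Choose positive rationals $\alpha,\beta$ with $(1+\alpha)(1+\beta)=1+W\cdot\mathrm{length}(I)$. Going through $I$ from $a_2$ to $a_1$, let $(\phi_1,\phi_2)$ move linearly along
\[
(0,1)\lra(-\alpha,0)\lra(0,-\beta)\lra(1,0)
\]
on intervals of lengths $\alpha/W$, $\alpha\beta/W$, $\beta/W$, with break points $a_3,a_4$. The Wronskian is now $W$ on all of $\tilde\fc$. It follows that $\phi_1$ is harmonic at its zeros $a_2,a_4$, and that $\phi_2$ is harmonic at its zeros $a_1,a_3$. Extend $\phi_i$ to the translates of $\fD$ so that it is even under $\sigma_i$ and odd under $\iota$, and by zero elsewhere. Being odd, it is harmonic at the fixed points of $\iota$.

Thus $\phi_1$ is harmonic outside the orbits of $a_1,a_3$. Choose an effective divisor $D_0$ on $Z_1$, whose pull-back to $Z$ retracts to these orbits, such that $D_0-\sigma_2D_0$ retracts to a non-zero multiple of the Laplacian of $\phi_1$. We may add to $D_0$ a divisor $D_1+\sigma_2D_1$ of large degree with the same kind of support. Lemma \ref{move} then gives a section $h$ for which $v(f_h)-N_1\phi_1$ is harmonic on $\Gamma_Z$, with $N_1\neq0$. This function is constant and odd, hence zero. In the same way we get $B$, whose zeros retract to the orbits of $a_2,a_4$, with $v(g_B)=N_2\phi_2$ on $\Gamma_Z$ and $N_2\neq0$.

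We have $v(g_B)=0$ on each component of $Z^\an\setminus\Gamma_Z$ which contains a zero of $h\cdot\sigma_2h$, and symmetrically for $v(f_h)$. So the pair is admissible, and \eqref{wronskian} vanishes outside the four translates of $\tilde\fc$. By Lemma \ref{auxiliary} (3), $\partial_w(\pi_*\{f_h,g_B\})=\pm2N_1N_2W\fc$. Finally we may replace $h$ and $B$ by powers.
\end{proof}

\begin{proof}[Proof of Theorem \ref{boundary}]
Suppose that a non-zero linear form $(\lambda_q)_q$ vanishes on the image, and extend each $\lambda_q$ to $1$-chains, with $\lambda_q=0$ for almost all $q$. Choose $w$ and $\fc$ with $\lambda_w(\fc)\neq0$. Put
\[
b(h,B)=\sum_q\lambda_q\partial_q(\pi_*\{f_h,g_B\}).
\]
The term of index $q$ involves finitely many directions, so it is locally constant in $(h,B)$ for the $q$-adic topology. Take the pairs of Lemma \ref{local} at $\infty$ and $w$. At the other primes with $\lambda_q\neq0$ take a pair coming from $Y$, for which $f_h=g_B=1$. On small neighborhoods of these pairs, $b$ is a non-zero constant. So $(\lambda_q)_q$ does not vanish on the boundary of $\pi_*$ of the element in Theorem \ref{exist}. This is a contradiction.
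\end{proof}

\section{Selmer groups of twists}\label{twist-sect}
\begin{sett}
Let $A$ be an abelian variety over $\Q$, let $E$ be a finite extension of $\Q_p$, and let $U$ be an absolutely irreducible direct summand of $V(A)\ot E$. Let $N\subset H^1(\Q_p,U)$ be a subspace. Let $\Sigma$ be a finite set of places containing $p$, $\infty$ and the bad primes of $A$. A character $\chi$ of $G_\Q$ of $p$-power order is \emph{split} if it is trivial on the decomposition groups at $\Sigma$. Enlarging $E$ when needed, we put for split $\chi$
\begin{align*}
\Sel(\chi)&=\{x\in H^1(\Q,U\ot\chi)\mid x_p\in N\},\\
\Sel^*(\chi)&=\{y\in H^1(\Q,U^*(1)\ot\chi^{-1})\mid y_p\in N^\perp,\ y_v=0\text{ for }v\neq p\}.
\end{align*}
\end{sett}

Put $t_w(U)=\dim H^2(\Q_w,U)$, and let $U^+$ be the fixed space of complex conjugation. By weights (Hodge--Tate weights at $p$), $H^0(\Q_w,U)=0$ for all primes $w$, and $U\ot\chi$ has no local cohomology outside $\Sigma$. Poitou--Tate duality gives the Greenberg--Wiles formula (cf.\ \cite[8.7.9]{NSW})
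\begin{equation}\label{GW}
\dim\Sel(\chi)-\dim\Sel^*(\chi)=\dim N+\sum_{w\neq p}t_w(U)-\dim U^+.
\end{equation}

\begin{prop}\label{twist}
There is a split character $\chi$ such that $\Sel(\chi)=0$ or $\Sel^*(\chi)=0$.
\end{prop}
\begin{proof}
Choose $\chi$ with $\dim\Sel(\chi)$ minimal. The twist $U\ot\chi$ is a summand for a Weil restriction of $A$. So, after enlarging $\Sigma$, we may assume that $\dim\Sel(\chi)\geq\dim\Sel(1)$ for all split $\chi$. Suppose that there are non-zero $x\in\Sel(1)$ and $y\in\Sel^*(1)$. Let $O$ be the ring of integers of $E$ and $T\subset U$ a stable lattice. After scaling, we represent $x$ and $y$ by cocycles in $T$ and $T^*(1)$, such that $y$ is a coboundary in $T^*(1)$ at each $v\in\Sigma\setminus\{p\}$.

\medskip\noindent\emph{Step 1.}
Let $L=\Q(\mu_{p^\infty},q^{1/p^\infty}:q\in\Sigma\text{ finite})$. We claim that there is $\sigma\in G_L$ such that $\sigma-1$ is invertible on $U$ and
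\begin{equation}\label{nonint}
\langle x(\sigma),(\sigma-1)^{-1}y(\sigma)\rangle\notin O(1).
\end{equation}
By Bogomolov's theorem \cite{Bo}, the image of $G_\Q$ on $V_pA$ is open in its Zariski closure $\mathbf G$, and some $z\in G_\Q$ acts by a scalar $\lambda$ of infinite order. Then $z$ acts by $\lambda^3$ on $U$, by $\lambda^{-1}$ on $U^*(1)$, and by $\lambda^2$ on $\Gal(L/\Q(\mu_{p^\infty}))$. Put $L'=L(A[p^\infty])$. As $z$ is central on $V_pA$ and these three scalars are distinct and different from $1$, inflation-restriction shows that $x$ and $y$ restrict to non-zero homomorphisms on $G_{L'}$. Using $z$ again, the image of $(x,y)$ on $G_{L'}$ contains a product $\Lambda_1\times\Lambda_2$ of non-zero $G_\Q$-stable subgroups. Their $O$-spans are lattices, since $U$ is irreducible.

The element $z$ acts on the Galois group of $L\cap\Q(A[p^\infty])$ over $\Q(\mu_{p^\infty})$ both trivially and by $\lambda^2$. So this group is finite, and the image of $G_L$ is open in $\mathbf G\cap\mathrm{Sp}$. Over $\C_p$ the latter group has a cocharacter with weights $\pm1$, namely twice the Hodge--Tate cocharacter minus the scalar one. Hence there are $\tau\in G_L$, arbitrarily close to $1$ on $U$, with $\tau-1$ invertible. For $\tau$ close enough to $1$, the form $\langle a,(\tau-1)^{-1}b\rangle$ is not integral on $\Lambda_1\times\Lambda_2$. Taking a second difference, the same is true of $\langle a+x(\tau),(\tau-1)^{-1}(b+y(\tau))\rangle$. So some $\sigma\in G_{L'}\tau$ satisfies \eqref{nonint}.

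Fix $s$ such that $p^s(\sigma-1)^{-1}$ is integral on $T$ and $T^*(1)$. For large $k$, choose a prime $\ell\notin\Sigma$ with a Frobenius element $\phi$ which agrees with $\sigma$ on $\mu_{p^{k+1}}$, on all $q^{1/p^k}$, on $T/p^k$, and under $x$ and $y$ modulo $p^k$. The surjection
\[
\psi:G_\Q\lra(\Z/\ell)^\times\lra\Gamma:=\Z/p^k
\]
is then trivial at $\Sigma$ and totally ramified at $\ell$. Let $G$ be the Galois group of the maximal extension of $\Q$ unramified outside $\Sigma\cup\{\ell\}$. It acts on $R=O[\Gamma]$ through $\psi$.

\medskip\noindent\emph{Step 2.}
We claim that, for some $c$ independent of $k$, the cocycle $p^cx$ lifts to a cocycle $G\to T\ot R$ whose class at $p$ lies in $N\ot R$.

For an $R$-module $P$, consider the cocycles $G\to T\ot_OP$ which satisfy on $G_{\Q_p}$ all the $O$-linear relations satisfied by the cocycles with class in $N$. They form a functor $\Hom_R(\cX,P)$, for a finitely generated $R$-module $\cX$. At a character $\chi$ of $\Gamma$, the rank of $\cX$ is $\dim\Sel(\chi)+\dim U$. So it is at least the rank $n$ at $\chi=1$.

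The torsion of $\cX_\Gamma$ has order at most $p^c$, with $c$ independent of $k$. Indeed, for $P=E/O$ the cocycles unramified at $\ell$ form a group independent of $k$. Its index is at most the order of the kernel of $\phi-\ell$ on $U/T$, which is bounded.

Take a presentation matrix of $\cX$ with $n+n'$ generators. Its minors of size $n'+1$ vanish, as $R$ is reduced. After row and column operations over $O$, its augmentation is diagonal with non-zero entries $a_1,\dots,a_{n'}$, whose product divides $p^c$. Cramer's rule gives $n$ vectors in its kernel whose augmentations are $a_1\cdots a_{n'}$ times a basis of $\Hom(\cX_\Gamma,O)$. This proves the claim.

\medskip\noindent\emph{Step 3.}
We now take all cochains modulo $p^k$. Reducing the lift modulo the square of the augmentation ideal gives a cochain $x_1$ with $dx_1=-p^c\psi\cup x$. At $v\in\Sigma$ it is a cocycle, and $x_1\cup y$ has local invariant zero. The $3$-cocycle $\psi\cup x\cup y$ is trivial at $\infty$, so it equals $d\vartheta$ for a cochain $\vartheta$ on $G$ \cite[8.6.10]{NSW}. Then
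\[
\kappa=p^s(p^c\vartheta+x_1\cup y)
\]
is a $2$-cocycle in $(O/p^k)(1)$, and its local invariants add up to zero. At $v\in\Sigma$ the cochain $\vartheta$ is a cocycle, so the invariant of $\kappa$ is divisible by $p^{c+s}$.

At $\ell$ we have $p^sy=dm$, where $m=p^s(\phi-1)^{-1}y(\phi)$. Adding $d(x_1\cup m)$ shows that $\kappa$ is cohomologous to $p^c\kappa'$, where $\kappa'=p^s\vartheta-\psi\cup x\cup m$ is a cocycle. Modulo $p^s$, the cochain $x\cup m$ is an unramified homomorphism with value $\langle x(\phi),m\rangle$ at $\phi$. This value is non-zero by \eqref{nonint}. Since $\psi$ is totally ramified, the invariant of $\kappa'$ is non-zero modulo $p^s$. For $k\geq c+s$ the invariants of $\kappa$ cannot add up to zero. This is a contradiction.
\end{proof}

\section{$p$-adic regulators of $K_2$ of curves}\label{reg-sect}
\subsection{Motivic classes of abelian varieties}
Let $A$ be an abelian variety over a number field or a non-archimedean local field $L$ of characteristic zero. Let
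\[
M(A/L)\subset H^1(L,V(A))
\]
be the $\Q_p$-span of the classes $\alpha_*\reg(\xi)$, for curves $C/L$, elements $\xi\in K_2^T(C)$ and homomorphisms $\alpha:J(C)\to A$. It is functorial in $A$ and in $L$. Homomorphisms of Jacobians come from correspondences, so $M(J(X)/K)$ is the image of \eqref{reg}. Shapiro's isomorphism is a restriction followed by a projection, so it maps $M(\Res_{L'/L}A'/L)$ into $M(A'/L')$.

For local $L$ put $t(A/L)=\dim H^2(L,V(A))$. By local duality, $H^2(L,V(A))$ is the space of coinvariants of $V_pA$. If $A$ has split semistable reduction, this is the period lattice of its Raynaud uniformization, tensored with $\Q_p$. For a Jacobian, $t(J(X)/L)$ is the first Betti number of the dual graph \cite[II, \S2]{Sa}.

\begin{prop}\label{global}
Let $A$ be an abelian variety over $\Q$, and let $\nu_w:G_{\Q_w}\to\Z_p$ be the unramified character sending Frobenius to $1$. Then the map
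\[
M(A/\Q)\lra\bigoplus_wH^2(\Q_w,V(A)),\qquad x\longmapsto(\nu_w\cup x)_w
\]
is surjective.
\end{prop}
\begin{proof}
Up to isogeny, $A$ is a factor of the Jacobian of a curve $C$ with a rational point. So we may assume $A=J(C)$. A direction $P$ along an edge of $\Gamma_w$ defines a two-dimensional local field. Kato's invariant \cite{Ka} identifies its group $H^3(-,\Z/p^n(2))$ with $\Z/p^n$, and sends $\nu_w\cup\xi$ to $\pm\partial_P(\xi)$; this includes the case $w=p$. Hence $\partial_w\ot\Q_p$ factors through $\xi\mapsto\nu_w\cup\reg(\xi)$. Since $H^2(\Q_w,V(A))$ and $H_1(\Gamma_w,\Q_p)$ have the same dimension, the assertion follows from Theorem \ref{boundary}.
\end{proof}

\subsection{The lower bound}
\begin{thm}\label{abelian}
Let $A$ be an abelian variety over $\Q$ with no non-zero factor of everywhere potentially good reduction. Then for every prime $p$,
\[
\dim M(A/\Q_p)\geq\dim A+t(A/\Q_p).
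\]
\end{thm}
\begin{proof}
We may assume that $A$ is simple. By Faltings' theorem \cite{Fa}, for large $E$ the representation $V(A)\ot E$ is a sum of absolutely irreducible representations $U$, cut out by idempotents of $\End(A)\ot E$. Let $N(U)$ be the corresponding summand of $M(A/\Q_p)\ot E$. The numbers $\dim U^+$ add up to $\dim A$, so it is enough to show
\begin{equation}\label{goal}
\dim N(U)\geq\dim U^++t_p(U).
\end{equation}

Suppose first that $t(U):=\sum_wt_w(U)$ is positive. Take $N=N(U)$ in \S\ref{twist-sect}. Let $\chi$ be split, with cyclic field $k$, and put $A'=\Res_{k/\Q}A_k$. Then $U\ot\chi$ is cut out of $V(A')$ by endomorphisms. As $p$ splits completely in $k$, we have $N(U\ot\chi)=N$. So the $U\ot\chi$-part of $M(A'/\Q)$ lies in $\Sel(\chi)$, and Proposition \ref{global} gives
\begin{equation}\label{lower}
\dim\Sel(\chi)\geq t(U)>0 .
\end{equation}
By Proposition \ref{twist} there is a split $\chi$ with $\Sel^*(\chi)=0$. Now \eqref{GW} and \eqref{lower} give \eqref{goal}.

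In general, choose a finite extension $L$ of some $\Q_w$ over which $A$ has split semistable, but not good, reduction. The rational period lattice is a non-zero vector space over the center of $\End(A)\ot\Q$. Hence $H^2(L,U)\neq0$ for every $U$. For large $n$ choose a totally real field $k$ of degree $n$, whose Galois closure has group $S_n$, such that
\[
k\ot\Q_w\cong L\times\Q_w^{\,n-[L:\Q_w]},
\]
and such that $p$ splits completely if $p\neq w$. Let $U_n$ be the tensor product of $U$ with the standard representation of $S_n$. It is cut out of $V(\Res_{k/\Q}A_k)$ by endomorphisms. It is absolutely irreducible, because for large $n$ the group $A_n$ is not a composition factor of the image of $G_\Q$ on $U$. Since $t(U_n)>0$, the inequality \eqref{goal} holds for $U_n$. Each of its three terms is $n$ times the corresponding term for $U$, up to $O(1)$. Letting $n\to\infty$ gives \eqref{goal} for $U$.
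\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem \ref{abelian} to $\Res_{F/\Q}(J/J^\flat)$. Over $\Q_p$ this is the product of the Weil restrictions from the fields $F_v$, and $t(J^\flat/F_v)=0$. This gives the first inequality. For the second, apply the first to $X_{F'}$, where $F'$ is a number field with $F'\ot\Q_p\cong K$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{SK1}]
By Suslin's exact sequence (see \cite[Appendix]{AS})
\[
0\lra H^0(X_K,{\mathscr K}_2)/p^n\lra H^2(X_K,\Z/p^n(2))\lra SK_1(X_K)[p^n]\lra0,
\]
the corank equals the dimension of the cokernel of \eqref{reg}.
\end{proof}

\begin{rem}\label{BK}
The conjecture of Bloch and Kato \cite{BK} predicts $M(A/\Q)=H^1(\Q,V(A))$ for all $A$. Assume this. Complex conjugation exchanges the two Hodge types, so $\dim U^+=\frac12\dim U$. The global Euler characteristic formula then improves \eqref{lower} to $\dim\Sel(\chi)\geq t(U)+\frac12\dim U$, whatever the reduction of $A$. The argument above gives $N(U)=H^1(\Q_p,U)$. So the Bloch--Kato conjecture implies that \eqref{reg} is surjective for every curve defined over a number field.
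\end{rem}

\section{Appendix : Counting configurations}
We prove Proposition \ref{count}, with the notation of \S\ref{random}. We assume that $\Sigma$ contains all primes up to a large number $Q$. Let $2r=\deg A_h$, and let $E_h$ be the coordinate algebra of $A_h$. Exponents denoted by $C,C_0$ depend only on Setting \ref{setting}, and not on $u$ or $\eta$. Powers of $\log S$ may depend on $u$. Implied constants may depend on all fixed data, except that those in $O(\eta)$ and $O(1/Q)$ do not depend on $\eta$ or $Q$.

\subsection{Hecke characters}
\begin{lem}\label{hecke}
Given $C_0$, there is $\eta_1>0$ such that, with probability $1-o(1)$, the algebra $E_h$ is a field and
\[
\Bigl|\sum_{\fp\in\cP_h}\chi(\fp)\Bigr|\leq y^{1-\eta_1}
\]
for every unitary Hecke character $\chi$ of $E_h$ of analytic conductor $\leq S^{C_0}$ which does not factor through the norm to $\Q$.
\end{lem}
\begin{proof}
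The monodromy group of $A_h$, both over $\Q$ and over $\ol\Q$, is $W=(\Z/2)^r\rtimes S_r$. Indeed it surjects onto $S_r$, and moving one zero of $h$ around a branch point of $Z\to Z_1$ changes one sign. The stabilizer $W_0$ of a point generates $W$ as a normal subgroup. Call a pair $(h,h')$ generic if its joint Galois group is $W\times W$. By the quantitative Hilbert irreducibility theorem \cite{Co}, the other pairs have proportion $O(S^{-1/3})$.

Let $(h,h')$ be generic, with fields $E,E'$. Suppose that Hecke characters $\chi,\chi'$ have the same pull-back to $EE'$. We claim that $\chi$ comes from $\Q$. View the characters on Weil groups. Let $\cW_1,\cW_2\subset\cW_\Q$ be the preimages of $W\times1$ and $1\times W$, so that $\cW_1\subset\cW_{E'}$ and $\cW_2\subset\cW_E$. The character $\chi=\chi'$ of $\cW_1\cap\cW_2$ is invariant under conjugation by $\cW_\Q$. Thus $(a,b)\mapsto\chi([a,b])$ is bimultiplicative on $\cW_1\times\cW_2$. It is trivial for $a\in\cW_1\cap\cW_E$, and hence for all $a$. So $ab\mapsto\chi'(a)\chi(b)$ is a character of $\cW_\Q$ which extends $\chi$, as claimed.

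Suppose that the exceptional $h$ have proportion at least $S^{-1/12}$. By Tur\'an's theorem there are $\asymp S^{1/6}$ of them which are pairwise generic. For each, choose an offending character $\chi_h$. Let $a_h$ be the multiplicative function, supported on squarefree integers, with $a_h(\ell)=\sum_{N\fp=\ell}\chi_h(\fp)$. The sum in the lemma is $\sum_{y<\ell\leq2y}a_h(\ell)+O(1)$, once we discard the negligible set of $h$ which vanish modulo some $\ell\in(y,2y]$.

For $h\neq h'$, the series $\sum a_h(n)\ol{a_{h'}(n)}n^{-s}$ is a Hecke $L$-function of $E_hE_{h'}$ times an Euler product which is $S^{o(1)}$ on $\mathrm{Re}\,s\geq3/4$. The $L$-function is entire by the claim. The convexity bound shows that smoothed sums of $a_h\ol{a_{h'}}$ of length $N$ are $O(N^{3/4}S^C)$. Fix $j$ such that $N=(2y)^j\geq S^{4C+4}$. The duality principle \cite[\S7.1]{IK} gives
\[
\sum_h\Bigl|\sum_{n\leq N}c_na_h(n)\Bigr|^2\ll N^{1+o(1)}\sum_n|c_n|^2.
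\]
Let $c_n$ be the indicator of the products of $j$ distinct primes in $(y,2y]$. If $j\eta_1<1$, each inner sum is $\gg y^{j(1-\eta_1)}$. Hence $S^{1/6}\ll y^{2j\eta_1+o(1)}$, which is false for small $\eta_1$.
\end{proof}

We call $h$ \emph{good} if it satisfies the conclusion of Lemma \ref{hecke}, has Galois group $W$, is non-zero modulo each prime outside $\Sigma$, and satisfies
\begin{equation}\label{AP}
\Bigl|\sum_{\ell\in I,\ \ell\equiv a\ (n)}\bigl(\#\{\fp\in\cP_h\mid\ell(\fp)=\ell\}-1\bigr)\Bigr|\leq y^{9/10}
\end{equation}
for all intervals $I\subset(y,2y]$, all $n\leq y^{1/20}$ and all $a$. Each sum in \eqref{AP} has mean $O(\sqrt y)$ and variance $O(y)$. So Chebyshev's inequality and a union bound show that $h$ is good with probability $1-O(1/Q)-o(1)$.

\subsection{Pairs of sections}
Fix a non-zero $B^0\in V_2$. For general $(h,h')$, the scheme $A_h\sqcup A_{h'}$ is \'etale, embeds in $Z_2$, and avoids the zeros of $B^0$ and the fixed points in $Z$. As $n_2\gg n_1$, the map
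\[
\mathrm{res}:V_2\lra E_h\times E_{h'},\qquad B\longmapsto B/B^0
\]
is then surjective. Spreading out and clearing denominators, we get a non-zero homogeneous polynomial $\Delta(h,h')$, integral on our sections and of degree depending only on Setting \ref{setting}, with the following properties. These conditions hold modulo each prime not dividing $\Delta$. The primes of $\Sigma$ and both discriminants divide $\Delta$. The image of the lattice of $V_2$ lies between $\Delta\cO$ and $\Delta^{-1}\cO$, where $\cO$ is the maximal order.

Put $H=h\cdot\sigma_2h$ and $H'=h'\cdot\sigma_2h'$, which are sections on $Y$. We call a prime $q\notin\Sigma$ \emph{degenerate} unless each of $H,H'$ has, modulo $q$, a simple zero which is neither a branch point nor a zero of the other.

\begin{lem}\label{pairs}
For every $A$ there is $A'$ with the following property. Fix $\fp_1,\fp_2$, and let $h,h'$ be independent random sections through them. Outside probability $O((\log S)^{-A})$,
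\begin{enumerate}
\item $|\Delta|\geq S^{\deg\Delta}(\log S)^{-A'}$;
\item $h$ and $h'$ have simple zeros at $\fp_1,\fp_2$ in the fibers, and $\ell_1,\ell_2$ are not degenerate;
\item the part of $\Delta$ supported on $\Sigma$ and the degenerate primes is at most $(\log S)^{A'}$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) is the usual estimate for small values of a real polynomial.

The degenerate pairs lie in a subvariety of codimension at least $3$. Indeed, if $H$ has fewer than three simple zeros outside the branch locus, then $h$ depends on at most $r/2+O(1)$ parameters, while $\dim V_1=r-O(1)$. Otherwise $h'$ must vanish above three given points. So (2) fails with probability $O(1/y)$.

Put $z=(\log S)^{2A}$. A prime $q\leq S^{1/2}$ other than $\ell_1,\ell_2$ is degenerate with probability $O(q^{-3})$. Before conditioning, the probability that some prime $q>S^{1/2}$ is degenerate is $O(S^{-1/2})$ by the geometric sieve \cite[Theorem 3.3]{Bh}. Conditioning multiplies this by $O(y^4)$. Summing over primes $q>z$ and over squarefree integers in $(z,z^2]$, we see that the product of the degenerate primes is at most $z$, outside probability $O(z^{-1})$. If (3) still fails, then $\Delta$ has a divisor $n\asymp z^{k}$, up to a factor $O(z)$, whose radical is $O(z)$; here $k$ is as large as we like. There are $O(z^2)$ such integers $n$, and each divides $\Delta$ with probability $O(n^{-1/(1+\deg\Delta)})$. This proves (3).
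\end{proof}

\subsection{The main term}
Let $\mathrm{Rs}(h,B)$ be the resultant, a bihomogeneous form whose $q$-adic valuation for $q\notin\Sigma$ measures $\cA_h\cap\cA_B$. For our pairs its absolute value at $q\in\Sigma$ is constant. We define $T$, and shrink the supports of the $\Phi_i$, so that the prime-to-$\Sigma$ part of $|\mathrm{Rs}(h,B)|$ is always $(1+O(\eta))N_0$, where
\[
N_0=(\sqrt2\,y)^u .
\]
For large $u$, the number $T$ exceeds any given power $S^C$.

Let $\varrho$ be the density of $\log(x_3\cdots x_u)$, for independent uniform $x_j\in[y,2y]$. Put
\[
\omega(\ell_1,\ell_2)=\frac{\ell_1\ell_2}{y^2}\,\varrho\Bigl(\log\frac{N_0}{\ell_1\ell_2}\Bigr).
\]
For $u\geq6$ it lies between two positive constants depending only on $u$.

For $q\notin\Sigma$ let $P_q(h)$ be the probability that $B$ has no zero on $\cA_h$ above $q$. Define $P_q(h,h')$ in the same way with $\cA_h\cup\cA_{h'}$. Put $P_q=1$ for $q\in\Sigma$. For good $h$ put
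\[
\rho_h=\frac{|\cP_h|^{u-2}y^2}{N_0\,\Res_{s=1}\zeta_{E_h}(s)}\prod_q\zeta_{E_h,q}(1)P_q(h),
\qquad
\mathfrak S(h,h')=\prod_q\frac{P_q(h,h')}{P_q(h)P_q(h')}.
\]
The factors at $q\nmid\Delta$ are $1$, and $P_q(h)\geq(1-1/q)^{2r}$. The residue is $O((\log S)^{2r})$. So $1/\rho_h$ is bounded by a power of $\log S$.

Fix $\fp_1,\fp_2$. Let $R_h(B)\leq u!$ be the number of configurations $(h,B,\fp_1,\fp_2,\dots)$, and let $\E_B$ denote the mean over random $B$ through $\fp_1,\fp_2$.

\begin{lem}\label{moments}
Let $u$ be large, and let $h,h'$ be good and satisfy the three conditions of Lemma \ref{pairs}. Then
\begin{align*}
\E_BR_h(B)&=(1+O(\eta))\,\omega\rho_h,\\
\E_BR_h(B)R_{h'}(B)&=(1+O(\eta))\,\omega^2\rho_h\rho_{h'}\mathfrak S(h,h').
\end{align*}
\end{lem}
\begin{proof}
We prove the second formula; the first is the same with one field. Put $\mathbf E=E_h\times E_{h'}$. On adelic vector spaces we use the Haar measures for which the rational points have covolume one. Up to a negligible error, the probability of $B$ is the value at $B$ of a product $\prod_vm_v$ of local probability densities. Here $m_\infty$ is proportional to $\Phi_2(\cdot/T)$, and $m_q$ is uniform on a lattice coset.

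For $q\notin\Sigma$, restrict $m_q$ to those $B$ which meet $\cA_h$ and $\cA_{h'}$ above $q$ only in $\fp_1,\fp_2$, and there transversally. Let $\Psi_v$ be the density of the image of $m_v$, so restricted, under $\mathrm{res}$. Then $\Psi=\prod_v\Psi_v$ is a smooth function of compact support on the ideles of $\mathbf E$. For $q\nmid\Delta$, the factor $\Psi_q$ is the indicator of the units.

The kernel of $\mathrm{res}$ has a lattice basis of size $O(S^C)$, which is much smaller than $T$. So Poisson summation along the fibers of $\mathrm{res}$ gives
\begin{equation}\label{idelic}
\E_BR_hR_{h'}=\sum_\varpi\sum_{\beta\in\mathbf E^\times}\Psi(\beta/\varpi)+O(1/y).
\end{equation}
Here $\varpi$ runs over the products of uniformizers indexed by $\cP_h^{u-2}\times\cP_{h'}^{u-2}$, where we omit the $O(1)$ points above primes dividing $\Delta$. The error accounts for those $B$ which pass through a further omitted point, or which meet $\cA_h$ or $\cA_{h'}$ twice above one prime. It is negligible compared with $\rho_h\rho_{h'}$.

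Now apply Poisson summation on the idele group of $\mathbf E$. The double sum becomes an integral, over pairs of unitary Hecke characters, of
\[
\widehat\Psi(\chi,\chi')\Bigl(\sum_{\fp\in\cP_h}\chi(\fp)\Bigr)^{u-2}\Bigl(\sum_{\fp\in\cP_{h'}}\chi'(\fp)\Bigr)^{u-2},
\]
with the same points omitted. We have $|\widehat\Psi|\leq\widehat\Psi(1,1)$. The finite conductors which occur divide a fixed power of $\Delta$. By Lemma \ref{pairs} (1), $\widehat\Psi$ decays rapidly once the archimedean parameters exceed a power of $\log S$. So only $O(S^C)$ components of the dual group matter, and we may take the analytic conductors to be at most $S^{C_0}$. There are three kinds of terms.

(a) Suppose that $\chi$ or $\chi'$ does not come from $\Q$. Lemma \ref{hecke} saves a factor $y^{-\eta_1(u-2)}$. For large $u$ all these terms together are negligible.

(b) Suppose that both come from $\Q$, and that one has a non-trivial Dirichlet part. Let $q\notin\Sigma$ be non-degenerate. The simple zero of $H$ gives an unramified place of $E_h$ whose ring of integers splits off from the image of the lattice. So $\Psi_q$ is invariant under the units at this place, and their norms fill $\Z_q^\times$. The same holds for $h'$. Thus the Dirichlet characters are unramified at $q$, and by Lemma \ref{pairs} (3) their conductors are bounded by a power of $\log S$. By \eqref{AP} and the Siegel--Walfisz theorem, these terms are negligible too.

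(c) The remaining characters are powers of the two idele norms. By \eqref{AP} and the prime number theorem they give, up to a factor $1+o(1)$,
\[
\frac{|\cP_h|^{u-2}|\cP_{h'}|^{u-2}}{\Res\,\zeta_{E_h}\cdot\Res\,\zeta_{E_{h'}}}\int\Psi(a,a')\,\varrho(\log|a|)\,\varrho(\log|a'|)\,d^\times a\,d^\times a'.
\]
Here $d^\times a$ is $da/|a|$ with the convergence factors $\zeta_{E_h,q}(1)$, so that the norm one idele class group has volume $\Res\,\zeta_{E_h}$. On the support of $\Psi$, both $|a|$ and $|a'|$ are $(1+O(\eta))N_0/\ell_1\ell_2$. The additive integral of $\Psi_q$ is $P_q(h,h')$, up to a factor $1+O(1/y)$ at $\ell_1,\ell_2$. This gives the formula.
\end{proof}

\begin{proof}[Proof of Proposition \ref{count}]
Give a configuration with good $h$ the mass
\[
\mathrm{Prob}(h)\,\mathrm{Prob}(B)/(m^2\rho_h),
\]
and give the others mass zero. This defines a symmetric measure $\bP$. Up to $o(1)$, the integral $\int F_1F_2\,d\bP$ is the $\bQ$-mean of $F_1F_2R_h(B)/\rho_h$ over good $h$.

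Fix $\fp_1,\fp_2$, and let $h,h'$ be independent through these points. We have $\mathfrak S=\prod_{q|\Delta,\,q\notin\Sigma}(1+O(1/q))$. A squarefree $n\leq S^{1/4}$ prime to $\Sigma$ and $\ell_1\ell_2$ divides $\Delta$ with probability at most $\prod_{q|n}O(1/q)$. Expanding the product, and using the divisor bound for the other $n$, we find that the mean of $|\mathfrak S-1|$ over the pairs with $\Delta\neq0$ is $O(1/Q)+o(1)$. Now expand the square in
\[
\E_B\Bigl|\E_h\Bigl[1_{\mathrm{good}}(h)\,F_1\cdot\Bigl(\frac{R_h(B)}{\rho_h}-\omega\Bigr)\Bigr]\Bigr|^2 .
\]
By Lemma \ref{moments}, the pairs satisfying Lemma \ref{pairs} contribute $O(\eta+1/Q)+o(1)$. The other pairs contribute $o(1)$ for large $A$, since $R_h/\rho_h$ is bounded by a power of $\log S$. By the Cauchy--Schwarz inequality and Lemma \ref{model} (1), the difference in Proposition \ref{count} is $O((\eta+1/Q)^{1/2})+o(1)$. As $\eta$ and $1/Q$ are arbitrarily small, this completes the proof.
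\end{proof}

\end{document}
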